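\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mink}{Minkowski's Linear Forms Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Khintchine divergence on affine subspaces]
{A short proof that affine subspaces are of Khintchine type for divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ram\'irez, Simmons and S\"uess proved that the divergence half of
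Khintchine's theorem holds on every affine coordinate subspace of
dimension at least two. We give a one-page proof which needs only the
theorems of Minkowski and Fubini. It covers coordinate lines as well,
with no condition on the base point. Together with Taylor's formula, the
same argument applies to every $C^2$ submanifold of positive dimension.
In particular, it proves their conjecture on general affine subspaces.
\end{abstract}

\maketitle

\section{Preliminaries and the main results}

Let $\psi:\NN\to(0,\infty)$ be an \emph{approximating function}, that
is, a non-increasing one. A point $\bx\in\RR^n$ is
\emph{$\psi$-approximable} if $\norm{q\bx}<\psi(q)$ for infinitely many
$q\in\NN$. Here $\norm{\cdot}$ is the distance to the integer lattice in
the maximum norm $|\cdot|$. By Khintchine's theorem, almost all points
of $\RR^n$ have this property as soon as
\begin{equation}\label{div}
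  \sum_{q=1}^{\infty}\psi(q)^n=\infty.
\end{equation}
This says nothing about a prescribed null set, such as the fibre
$\{\balpha\}\times\RR^m$ above a given $\balpha\in\RR^{n-m}$ with $m<n$.
Sets of the form $\{\balpha\}\times\RR^m$, and their images under
permutations of the coordinates, are the \emph{affine coordinate
subspaces}. A submanifold $\cM\subseteq\RR^n$ is of \emph{Khintchine
type for divergence} if almost all of its points are $\psi$-approximable
for each approximating function satisfying \eqref{div}.

\begin{remark*}
The known examples fall into three groups.
\begin{itemize}
\item \emph{Coordinate subspaces.} Following work of Ram\'irez on
  hyperplanes \cite{Ram}, the property was established by Ram\'irez,
  Simmons and S\"uess for all coordinate subspaces of dimension at least
  two; see \cite[Theorem~1]{RSS} and \cite[Chapter~3]{Sue}. By a separate
  argument, based on ubiquity, they treated coordinate lines whose base
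  point has dual Diophantine type less than $n$.
\item \emph{General affine subspaces.} Alvey \cite{Alv} and Huang
  \cite{Hua} obtained the property under Diophantine conditions on the
  subspace. That no condition is needed is conjectured in \cite{RSS} and
  listed as an open problem in \cite{Hua}.
\item \emph{Non-degenerate manifolds.} Planar curves were treated in
  \cite{BDV}, analytic manifolds in \cite{Ber}, curves in $\RR^n$ in
  \cite{BVVZ}, and the general case in \cite{BD}.
\end{itemize}
\end{remark*}

Our main purpose is a simple proof of the following statement. For
$m\geq2$ it is the theorem of Ram\'irez, Simmons and S\"uess.

\begin{theorem}\label{thm:coord}
For $1\leq m\leq n$, all $m$-dimensional affine coordinate subspaces of
$\RR^n$ are of Khintchine type for divergence.
\end{theorem}

The proof in \cite{RSS,Sue} counts the $q$ with
$\norm{q\balpha}<\psi(q)$, shows that the sum of $\psi(q)^m$ over these
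$q$ diverges, and then invokes Gallagher's non-monotonic version of
Khintchine's theorem \cite{Gal}. That theorem rests on overlap estimates
and a zero--one law, and it fails for $m=1$. We use no form of
Khintchine's theorem, no overlap estimate and no zero--one law. We work
on a line, merge the overlapping approximation intervals into connected
components, and keep only the least denominator in each component. The
case $m=n$ is itself a proof of the divergence half of Khintchine's
theorem.

The argument barely uses the shape of the subspace, and a small change
gives more.

\begin{theorem}\label{thm:manifolds}
Every $C^2$ submanifold of $\RR^n$ of positive dimension is of
Khintchine type for divergence. In particular, this holds for every
affine subspace of positive dimension.
\end{theorem}

The only arithmetic input is the following classical fact; see
\cite[Chapter~II]{Sch}.

\begin{mink}
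Let $L_0,\dots,L_n$ be real linear forms in $n+1$ variables with
determinant $\pm1$, and let $A_0,\dots,A_n$ be positive numbers with
product $1$. Then some non-zero $\bz\in\ZZ^{n+1}$ satisfies
$|L_0(\bz)|\leq A_0$ and $|L_j(\bz)|<A_j$ for $1\leq j\leq n$.
\end{mink}

\begin{remark*}
Several ingredients are borrowed. The system \eqref{minksys} below is
the starting point of the ubiquity argument in \cite[\S4]{RSS}, and the
integral \eqref{layer} is a continuous form of the partial summation in
\cite[\S2]{RSS}. The combination of Minkowski's theorem with Taylor's
formula in Section~\ref{sec:manifolds} is that of Beresnevich, Lee,
Vaughan and Velani \cite[Theorem~4]{BLVV}. The step which appears to be
new is Lemma~\ref{lem:intervals}. Its idea of charging each
complementary interval of a closed set by its length is modelled on the
classical estimate for the Marcinkiewicz integral
\cite[Chapter~I]{Ste}. Close in spirit is the recent work of Koivusalo
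and Ward \cite{KW}, who use Dirichlet-type theorems and solutions of
least height to show that $\varepsilon$-badly approximable points, also
on $C^2$ manifolds, form mean porous sets. Their results concern power
functions $\psi$.
\end{remark*}

\section{Proof of Theorem \ref{thm:coord}: Coordinate subspaces}
\label{sec:coord}

Write $\lambda$ for Lebesgue measure on $\RR$. In the three lemmas of
this paper, $\psi$ is an approximating function with $\psi\leq1$. The
first lemma says that few points can stay outside a family of intervals
while being close to it at many scales.

\begin{lemma}\label{lem:intervals}
Let $\cR$ be a finite set of pairs $(p,q)\in\ZZ\times\NN$ with
$0\leq p\leq q$. Let $E\subseteq[0,1]$, $T\subseteq(0,1)$ and
$w:T\to(0,\infty)$ be measurable. Suppose that each $y\in E$ has the
following two properties.
\begin{itemize}
\item[\textup{\textbf{(A)}}] For all $(p,q)\in\cR$ we have
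  $|qy-p|\geq\psi(q)$.
\item[\textup{\textbf{(B)}}] For each $t\in T$ there is $(p,q)\in\cR$
  with $\psi(q)>t$ and $|qy-p|<1/w(t)$.
\end{itemize}
Then $\lambda(E)\int_T w(t)\,dt\leq3$.
\end{lemma}

\begin{proof}
Let $U\subseteq(-1,2)$ be the union of the intervals
$\{y\in\RR:|qy-p|<\psi(q)\}$ over $(p,q)\in\cR$. For each connected
component $I$ of $U$, put
\[
  q_I=\min\{q:(p,q)\in\cR,\ p/q\in I\}.
\]
Since $I$ contains one of the intervals with denominator $q_I$, we have
$\lambda(I)\geq2\psi(q_I)/q_I$.

Fix $t\in T$. Given $y\in E$, take $(p,q)$ as in \textbf{(B)} and let
$I$ be the component containing $p/q$. Then $q_I\leq q$, so
\[
  \psi(q_I)>t
  \qquad\text{and}\qquad
  \operatorname{dist}(y,I)<\frac{1}{q_I\,w(t)}.
\]
By \textbf{(A)}, $y\notin I$. Hence $y$ lies in one of the two intervals
of length $1/(q_Iw(t))$ adjacent to $I$. It follows that
\[
  \lambda(E)\,w(t)\leq\sum_{I:\ \psi(q_I)>t}\frac{2}{q_I}.
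\]
Now integrate over $t\in T$. A component $I$ contributes only for
$0<t<\psi(q_I)$, and so
\[
  \lambda(E)\int_T w(t)\,dt
  \leq\sum_I\frac{2\psi(q_I)}{q_I}
  \leq\sum_I\lambda(I)\leq3.\qedhere
\]
\end{proof}

Minkowski's theorem supplies \textbf{(B)}. The outcome is an inequality
which is uniform in the base point.

\begin{lemma}\label{lem:line}
Let $\balpha\in\RR^{n-1}$ and $Q\in\NN$, and let $E$ be the set of
$y\in[0,1]$ such that $\norm{q(\balpha,y)}\geq\psi(q)$ for
$q=1,\dots,Q$. Then
\[
  \lambda(E)\sum_{q=1}^{Q}\psi(q)^n\leq4n.
\]
\end{lemma}

\begin{proof}
For $0<t<1$, put
\[
  N(t)=\#\{1\leq q\leq Q:\psi(q)>t\},
  \qquad
  w(t)=N(t)\,t^{n-1}.
\]
By monotonicity, the integers counted by $N(t)$ are $1,\dots,N(t)$.
Moreover,
\begin{equation}\label{layer}
  \int_0^1w(t)\,dt
  =\sum_{q=1}^{Q}\int_0^{\psi(q)}t^{n-1}\,dt
  =\frac1n\sum_{q=1}^{Q}\psi(q)^n.
\end{equation}
We apply Lemma~\ref{lem:intervals} with $T=\{t\in(0,1):w(t)\geq1\}$ and
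\[
  \cR=\{(p,q):1\leq q\leq Q,\ 0\leq p\leq q,\ \norm{q\balpha}<\psi(q)\}.
\]
Property \textbf{(A)} holds by the definition of $E$. For \textbf{(B)},
let $y\in E$ and $t\in T$. Minkowski's theorem gives, after a change of
sign if necessary, a non-zero $(q,p,\br)\in\ZZ\times\ZZ\times\ZZ^{n-1}$
with
\begin{equation}\label{minksys}
  0\leq q\leq N(t),\qquad
  |qy-p|<\frac1{w(t)},\qquad
  |q\balpha-\br|<t.
\end{equation}
(For $n=1$ the last condition is absent.) The last two bounds are at
most $1$, so $q=0$ would force $p=0$ and $\br=\boldsymbol0$. Thus
$1\leq q\leq N(t)$, whence $\norm{q\balpha}<t<\psi(q)$. Also
$|qy-p|<1$ gives $0\leq p\leq q$. So $(p,q)\in\cR$, and \textbf{(B)}
holds.

Since $w<1$ outside $T$, Lemma~\ref{lem:intervals} yields
$\lambda(E)\int_0^1w(t)\,dt\leq3+1$. By \eqref{layer}, this is the
claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coord}]
Let $\psi$ be any approximating function satisfying \eqref{div}, and fix
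$\balpha\in\RR^{n-1}$. For $k\in\NN$, the function
$\psi_k=\min\{\psi,1/k\}$ is either constant or eventually equal to
$\psi$, so it also satisfies \eqref{div}. Apply Lemma~\ref{lem:line} to
each $\psi_k$ and let $Q\to\infty$. We find that for almost every
$y\in[0,1]$ there are $q_1,q_2,\ldots\in\NN$ with
\[
  \norm{q_k(\balpha,y)}<\min\{\psi(q_k),1/k\}
  \qquad\text{for all }k\in\NN.
\]
If $y$ is irrational, then $0<\norm{q_ky}<1/k$, so the $q_k$ take
infinitely many values and $(\balpha,y)$ is $\psi$-approximable. By
periodicity, this holds for almost every $y\in\RR$.

This proves the theorem for the lines $\{\balpha\}\times\RR$. After a
permutation of the coordinates, any affine coordinate subspace of
positive dimension is fibred by such lines, and Fubini's theorem
finishes the proof.
\end{proof}

\begin{remark*}
The denominator $q$ in \eqref{minksys} may be far smaller than $N(t)$.
The ubiquity argument of \cite{RSS} has to discard such solutions, and
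this is where a Diophantine condition on $\balpha$ enters.
Lemma~\ref{lem:intervals} keeps them. A component with small $q_I$
accounts for more of $E$, in proportion to $1/q_I$, but the lower bound
for its length carries the same factor.
\end{remark*}

\section{Proof of Theorem \ref{thm:manifolds}: General subspaces and
manifolds}\label{sec:manifolds}

We now let the base point vary with $y$ and apply Minkowski's theorem
along the tangent line.

\begin{lemma}\label{lem:curve}
Let $f:[0,1]\to\RR^{n-1}$ be of class $C^2$, and let $K\geq1$ be an
upper bound for $|f'|$ and $|f''|$. Let $Q\in\NN$, and let $E$ be the
set of $y\in[0,1]$ such that $\norm{q(f(y),y)}\geq3K\psi(q)$ for
$q=1,\dots,Q$. Then
\[
  \lambda(E)\sum_{q=1}^{Q}\psi(q)^n\leq5n.
\]
\end{lemma}

\begin{proof}
Define $N(t)$ and $w(t)$ as before. This time take
$T=\{t\in(0,1):w(t)\geq t^{-1/2}\}$ and
\[
  \cR=\{(p,q):1\leq q\leq Q,\ 0\leq p\leq q,\
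  \norm{qf(p/q)}<2K\psi(q)\}.
\]
If $y\in[0,1]$ and $|qy-p|<\psi(q)$ for some $(p,q)\in\cR$, then
$\norm{qy}<\psi(q)$ and
\[
  \norm{qf(y)}\leq\norm{qf(p/q)}+K|qy-p|<3K\psi(q),
\]
so $y\notin E$. This is \textbf{(A)}.

For \textbf{(B)}, let $y\in E$ and $t\in T$, and consider the system
\[
  0\leq q\leq N(t),\qquad
  |qy-p|<\frac1{w(t)},\qquad
  |qf(y)+(p-qy)f'(y)-\br|<t.
\]
The linear forms are triangular in $(q,p,\br)$ with diagonal entries
$\pm1$, so Minkowski's theorem gives a non-zero integer solution. Since
$1/w(t)\leq t^{1/2}<1$, we see as in Lemma~\ref{lem:line} that
$1\leq q\leq Q$, $0\leq p\leq q$ and $\psi(q)>t$. By Taylor's formula,
\[
  |qf(p/q)-qf(y)-(p-qy)f'(y)|
  \leq\frac{K(p-qy)^2}{2q}\leq\frac{K}{w(t)^2}\leq Kt.
\]
Hence $\norm{qf(p/q)}<t+Kt<2K\psi(q)$. So $(p,q)\in\cR$, and
\textbf{(B)} holds.

The integral of $w$ outside $T$ is at most $\int_0^1t^{-1/2}\,dt=2$.
Lemma~\ref{lem:intervals} therefore gives
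$\lambda(E)\int_0^1w(t)\,dt\leq3+2$, and we conclude by \eqref{layer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
Let $\psi$ be an approximating function satisfying \eqref{div}. Given
$f$ and $K$ as in Lemma~\ref{lem:curve}, apply that lemma to
$\psi_k/(3K)$ for each $k\in\NN$ and let $Q\to\infty$. Exactly as in the
proof of Theorem~\ref{thm:coord}, the point $(f(y),y)$ is
$\psi$-approximable for almost every $y\in[0,1]$.

The same then holds for a $C^2$ map $f$ on any compact interval. Indeed,
extend $f$ to $\RR$ by its second-order Taylor polynomials at the
endpoints, and apply the above to the maps $y\mapsto f(y+j)$ with
$j\in\ZZ$.

Finally, a $C^2$ submanifold of dimension $m\geq1$ is a countable union
of pieces which, after a permutation of the coordinates, are graphs
$\{(g(\bx),\bx):\bx\in B\}$. Here $B\subseteq\RR^m$ is a compact box and
$g$ is of class $C^2$. Null sets of such a piece correspond to Lebesgue
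null sets of $B$. Fixing $x_1,\dots,x_{m-1}$ and writing $y=x_m$ gives a
curve $(f(y),y)$ of the kind just treated, so the result follows from
Fubini's theorem.
\end{proof}

\begin{remark*}
Theorem~\ref{thm:manifolds} concerns homogeneous approximation and
Lebesgue measure. It does not recover the inhomogeneous statements, the
Hausdorff measure statements or the counting estimates in
\cite{BDV,Ber,BVVZ,BD,Hua}.
\end{remark*}

\end{document}
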